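# The lattice dichotomy for Minkowski content: a sharp threshold on the line and a counterexample to Lapidus's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kesseböhmer and Kombrink proved that the limit set of an analytic conformal graph directed system on the line has a local Minkowski content if and only if the system is non-lattice. We replace analyticity by $C^{1+\alpha}$ regularity, with $\alpha$ larger than the dimension of the limit set, and show that this threshold is sharp. For sufficiently smooth systems we prove the same dichotomy for the total Minkowski content. We then show that the dichotomy fails in high dimensions, even for similarities: for every large $d$ there is a Minkowski measurable lattice self-similar set in $\mathbb R^d$ of dimension $d-\frac12$ satisfying the open set condition. This disproves a conjecture of Lapidus from 1993. In the plane we prove the conjecture under strong separation.

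## 1. Introduction

Let $K\subset\mathbb R^d$ be compact, with Minkowski dimension $D$ and closed $\varepsilon$-neighbourhood $K_\varepsilon$. Write $|\cdot|$ for Lebesgue measure. The set $K$ is *Minkowski measurable* if $\varepsilon^{D-d}|K_\varepsilon|$ has a positive finite limit as $\varepsilon\to0$. Its *local Minkowski content* is the weak limit of $\varepsilon^{D-d}|K_\varepsilon\cap\cdot|$. For $d=1$, its *local fractal Euler characteristic* is the weak limit of $\frac12\varepsilon^D\#(\partial K_\varepsilon\cap\cdot)$.

A conformal system is *lattice* if its geometric potential is cohomologous to a function with values in a discrete subgroup of $\mathbb R$. For an iterated function system (IFS) of similarities, this means that all ratios are integer powers of one number.

### Previous results

**On the line.** The main theorem of Kesseböhmer and Kombrink [KK15, Theorem 3.7] concerns $C^{1+\alpha}$ conformal graph directed systems (cGDS) with Lebesgue null limit set. Both local limits exist if the system is non-lattice. Neither exists if it is lattice and *analytic*.

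Non-existence of the total content is proved there for lattice systems of similarities. It fails for some $C^{1+\alpha}$ lattice systems [KK12, KK15], although those examples have no local content. The existence theory was extended to infinite systems in $\mathbb R^d$ in [KK17].

**In $\mathbb R^d$.** Lapidus [La, Conjecture 3] conjectured that a self-similar set with the open set condition (OSC) and $d-1<D<d$ is Minkowski measurable if and only if it is non-lattice. In [KPW] the conjecture is extended to all non-integer $D$.

Gatzouras [Ga] proved measurability in the non-lattice case. Kombrink and Winter [KW] completed the case $d=1$, following work of Lapidus, Falconer and van Frankenhuijsen. For $d\ge2$, Kombrink, Pearse and Winter [KPW] proved non-measurability of lattice sets whose generator has piecewise polynomial parallel volume. Freiberg and Lippold [FL25, FL26] proved it for certain families of strongly separated planar sets. The general conjecture is recorded as open in [FL26].

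### New results

In Theorem A, $C^\alpha$ means $C^{k,\beta}$, where $\alpha=k+\beta$ and $0<\beta\le1$.

**Theorem A.** *Let $\Phi$ be a cGDS on $\mathbb R$ in the sense of [KK15], with aperiodic irreducible incidence matrix and maps of class $C^{1+\alpha}$, $\alpha>0$. Suppose its limit set $F$ is Lebesgue null, of dimension $\delta$.*

1. *If $\alpha>\delta$, then each of the two local limits exists if and only if $\Phi$ is non-lattice.*
2. *This is sharp. For every $\delta\in(0,1)$ there is a lattice $C^{1+\delta}$ IFS with a limit set of dimension $\delta$ for which both local limits exist.*
3. *If $\alpha>\max\{2\delta,\delta/(1-\delta)\}$, then $F$ is Minkowski measurable if and only if $\Phi$ is non-lattice. This covers all $C^\infty$ systems.*

Part 3 strengthens [KK15] even for analytic systems.

**Theorem B.** *There is $d_0$ such that for every $d\ge d_0$ there is a finite IFS of similarities of $\mathbb R^d$ with the following properties. It satisfies the OSC, and all its ratios are powers of $1/4$. Its attractor has dimension $d-\frac12$, is Minkowski measurable, and has a local Minkowski content.*

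Thus Lapidus's conjecture is false in its original range $d-1<D<d$.

**Theorem C.** *No lattice self-similar set in $\mathbb R^2$ with the strong separation condition is Minkowski measurable.*

This includes the sets of [FL25, FL26]. We do not optimise $d_0$, and we do not claim that the exponent in Theorem A(3) is sharp. The conjecture under the OSC alone is not settled here for $2\le d<d_0$.

Theorem A is proved in Section 2, Theorem C in Section 3, and Theorem B in Sections 4–7. The three proofs are independent, and so is their notation.

We use the renewal theorem [EFP] in the following form. Suppose that $p_i>0$, $\sum p_i=1$, and the positive integers $k_i$ have greatest common divisor 1. Put $u_0=1$, $u_n=0$ for $n<0$, and $u_n=\sum p_iu_{n-k_i}$ for $n\ge1$. Then $u_n\to u_\infty>0$.

## 2. Proof of Theorem A

We use the notation of [KK15]. The maps are $\phi_e:X_{t(e)}\to X_{i(e)}$, the code map is $\pi$, the shift is $\sigma$, and $\xi(\omega)=-\log|\phi'_{\omega_1}(\pi\sigma\omega)|$. Let $F_v$ be the perfect set coded by the paths starting at the vertex $v$.

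The non-lattice implications are in [KK15]. So assume that
$$\xi\equiv\psi-\psi\circ\sigma\pmod a$$
with $\psi$ continuous and $a>0$.

**Gaps.** A gap is a bounded complementary interval. All but finitely many gaps of $F$ have the form $\phi_w(L)$, where $w$ is a nonempty word and $L$ is one of the finitely many primary gaps.

Let $B$ be an interval that meets $F$ and has no endpoint in $F$. Let $N_B(s)$ count the gaps in $B$ longer than $s$. By [KK15, Theorem 3.7(iii)], $N_{\mathbb R}(s)\asymp s^{-\delta}$. Since $B$ contains a set $\phi_w(X_v)$ for every $v$, also $N_B(s)\asymp s^{-\delta}$.

For small $\varepsilon$, both $\#(\partial F_\varepsilon\cap B)$ and the right derivative of $|F_\varepsilon\cap B|$ equal $2N_B(2\varepsilon)+2$. The monotone density theorem therefore gives the following form of the Lapidus–Pomerance criterion [LP]:

- $F$ is Minkowski measurable if and only if $s^\delta N_{\mathbb R}(s)$ converges as $s\to0$.
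- Each local limit exists if and only if $s^\delta N_B(s)$ converges for all such $B$.

If $s^\delta N_B(s)$ converges, its limit is positive. In that case
$$\text{every arc of }\mathbb R/a\mathbb Z\text{ contains }\log|U|\text{ for infinitely many gaps }U\subset B.\tag{1}$$

**A change of coordinates.** We use a standard linearisation. For each $v$ choose edges with $t(e_1)=v$ and $t(e_{n+1})=i(e_n)$, and put $f_n=\phi_{e_n}\circ\dots\circ\phi_{e_1}$. Fix $x_v=\pi\omega^v\in F_v$ and define on $X_v$
$$H_v(x)=\psi(\omega^v)+\sum_{n\ge0}\Big(\log|\phi'_{e_{n+1}}(f_nx)|-\log|\phi'_{e_{n+1}}(f_nx_v)|\Big).$$

The series converges in $C^{\min(\alpha,1)}$, because $f_n$ contracts exponentially. Its partial sums are $\log|f_n'(x)/f_n'(x_v)|$. If these are bounded in $C^\beta$, then $\|f_n'\|_{C^\beta}$ decays exponentially, and the chain rule gives convergence in $C^{\min(\beta+1,\alpha)}$. Hence $H_v\in C^\alpha$.

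The lattice relation and the uniform continuity of $\psi$ give $H_v(\pi\omega)\equiv\psi(\omega)\pmod a$ for paths $\omega$ starting at $v$. Let $g_v$ be a primitive of $\exp H_v$, and put $\tilde\phi_e=g_{i(e)}\circ\phi_e\circ g_{t(e)}^{-1}$. Then
$$\log|\tilde\phi_e'(g_{t(e)}\pi\omega)|\equiv\psi(e\omega)-\xi(e\omega)-\psi(\omega)\equiv0\pmod a.$$

So the $C^\alpha$ function $\log|\tilde\phi'_e|$ is locally constant on the perfect set $g_{t(e)}(F_{t(e)})$. Its derivatives of positive order less than $\alpha$ therefore vanish there. By Taylor's theorem and the mean value theorem, every gap $U$ of this set satisfies
$$\log|\tilde\phi_eU|-\log|U|\in a\mathbb Z+O(|U|^\alpha).\tag{2}$$

**Parts 1 and 3.** Let $\Theta\subset\mathbb R/a\mathbb Z$ be the closure of the set of numbers $\log|g_{i(w_1)}(\phi_wL)|$.

Fix a small $s$. Given a gap $\phi_wL$, delete letters from the left of $w$ as long as the resulting gap is shorter than $s$. We end at a gap of length at least a constant times $s$, and there are $O(s^{-\delta})$ such gaps. The lengths along the way grow geometrically, so the errors in (2) add up to $O(s^\alpha)$. Thus $\Theta$ is covered by $O(s^{-\delta})$ arcs of length $O(s^\alpha)$. Its upper box dimension is at most $\delta/\alpha$.

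For $U=\phi_wL$, $v=i(w_1)$ and an endpoint $x$ of $U$, we have
$$\log|U|\in\Theta-H_v(x)+o(1)\qquad(|U|\to0).\tag{3}$$

If $\alpha>\delta$, then $\Theta$ misses an arc. Take $B$ inside the interior of some $\phi_e(X_{t(e)})$, so short that $H_{i(e)}$ is nearly constant on it. Then (3) contradicts (1). This proves part 1.

By (3), all limit points of $\log|U|$ modulo $a$, as $|U|\to0$, lie in the compact set $\bigcup_v(\Theta-H_v(F_v))$. Its upper box dimension is at most $\delta/\alpha+\delta/\min(\alpha,1)$. Under the hypothesis of part 3 this is less than 1, so (1) fails for $B=\mathbb R$. This proves part 3.

**Part 2.** The example is a rearrangement of the Cantor set with gaps $j^{-p}$; see [ACM] for that set. Nonlinear systems with constant derivative on the attractor appear in [ABRS].

Put $p=1/\delta$ and $r=2^{-p}$. For $w\in\{0,1\}^n$ put
$$j(w)=2^n+\sum_{k=1}^nw_k2^{k-1}.$$
This is a bijection from finite words to positive integers, and $j(iw)=2j(w)+i$. Let $F$ be the Lebesgue null Cantor set in which each construction interval $I_w$ splits into $I_{w0}$, a gap $U_w$ of length $j(w)^{-p}$, and $I_{w1}$. Then
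$$|U_{iw}|/|U_w|=r(1-\theta_{i,w}),\qquad0\le\theta_{i,w}\le1-(2/3)^p,\qquad\theta_{i,w}=O(|U_w|^\delta).$$

Choose a smooth $b\ge0$, supported in $(0,1)$, with $\int b=1$ and $(1-(2/3)^p)\max b<1$. Let $b_w$ be $b$ composed with the increasing affine map from $U_w$ onto $(0,1)$. Define $\phi_i'=r(1-\theta_{i,w}b_w)$ on $U_w$, and $\phi_i'=r$ elsewhere. This function is $\delta$-Hölder, bounded away from zero, and at most $r$.

With the appropriate constant of integration, $\phi_i$ maps each $U_w$ onto $U_{iw}$. So $(\phi_0,\phi_1)$ is a $C^{1+\delta}$ IFS with limit set $F$. It is lattice, since $\xi$ is constant.

If $u$ has length $m$, the gaps in $I_u$ correspond to the integers $j\ge2^m$ in one residue class modulo $2^m$. The number of them longer than $s$ is asymptotic to $2^{-m}s^{-\delta}$. So $F$ has dimension $\delta$, and both local limits exist. ∎

## 3. Proof of Theorem C

As in [KW, FL26], we find a point where the parallel volume is not smooth. Concavity will prevent this singularity from cancelling.

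Let the ratios be $r^{k_i}$, with $\gcd(k_i)=1$. By a theorem of Kneser and Stachó [Kn, St], the parallel area of a compact planar set is locally absolutely continuous, and its derivative divided by $\varepsilon$ is non-increasing. Equivalently, $W(x)=|K_{\sqrt x}|$ is concave.

Let $2h>0$ be the least distance between two first-level pieces of $K$. Then
$$W(x)=\sum_ir^{2k_i}W(r^{-2k_i}x)-E(x),$$
where $E(x)=0$ for $x\le h^2$. Moreover $E(h^2+t)\ge ct^{3/2}$ for small $t>0$, because the overlap contains the intersection of two discs of radius $\sqrt{h^2+t}$ with centres $2h$ apart.

For $n\in\mathbb Z$ put $W_n(x)=r^{n(D-2)}W(r^{2n}x)$ and
$$\Delta_n=W_n(h^2+t)+W_n(h^2-t)-2W_n(h^2).$$
Concavity gives $\Delta_n\le0$ for all $n$, and $\Delta_0\le-ct^{3/2}$. If $r^2(h^2+t)<h^2$, then $\Delta_n=\sum_ir^{k_iD}\Delta_{n-k_i}$ for $n\ge1$. By induction, $\Delta_n\le-cu_nt^{3/2}$, where $u_n$ is the renewal sequence.

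If $K$ were Minkowski measurable, $W_n(x)$ would converge to a multiple of $x^{1-D/2}$. The second difference of this limit is $O(t^2)$. Since $u_\infty>0$, this is a contradiction for small $t$. ∎

## 4. Theorem B: reduction to a finite problem

Our set is a carpet. We remove a polyhedral open set $H$ from a polytope $T$ and tile the rest by small copies of $T$. We need a certain periodisation of the inner parallel volume of $H$ to be constant.

Prisms of suitably distributed sizes make it nearly constant. The error is a very small function of the form $\sqrt\varepsilon$ minus a piecewise polynomial. Section 5 constructs polyhedra that produce such functions exactly, up to small piecewise polynomial terms. Section 6 removes those terms, and Section 7 fits all the pieces into $T$.

### Tiles

Put $D=d-\frac12$ and $\mathbb D=\mathbb Z[\frac12]$. Write $\mathbb R^d=\mathbb R^{d-2}\times\mathbb R^2$, with coordinates $x_i$ on the first factor. On the second factor fix linear forms $\ell_1,\ell_2$ such that $\ell_1$, $\ell_2$ and $\ell_1+\ell_2$ have norm 1. The *admissible hyperplanes* are
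$$x_i=c,\quad x_i\pm x_j=2c,\quad\ell_1=c,\quad\ell_2=c,\quad\ell_1+\ell_2=c\qquad(c\in\mathbb D).$$

Those with $c\in4^{-k}\mathbb Z$ are the mirrors of an affine reflection group. They cut $\mathbb R^d$ into *grid tiles*, each congruent to $4^{-k}T$, where
$$T=\{0\le x_1\le\dots\le x_{d-2}\le1\}\times\{\ell_1,\ell_2\ge0,\ \ell_1+\ell_2\le1\}.$$
These subdivisions are nested.

A *tile of level* $k\in\mathbb Z$ is any isometric copy of $4^{-k}T$. Its *weight* is $4^{-kD}$. A *tiling* is a finite decomposition into tiles with disjoint interiors, and its weight is the sum of their weights. Subdividing a tile into its $4^d$ children doubles its weight.

**Lemma 1.** *Let $Z$ be a finite union of grid tiles. Suppose that for all $s>0$,*
$$|\{x\in Z:\operatorname{dist}(x,Z^c)\le s\}|\le\sum_i\min(\alpha_is,\beta_i).$$
*Then $Z$ has a tiling of weight $O_d(\sum_i\sqrt{\alpha_i\beta_i})$.*

*Proof.* Use the maximal grid tiles contained in $Z$. On such a tile of level $k$ we have $\operatorname{dist}(x,Z^c)=O(4^{-k})$, and its weight is $2^k/|T|$ times its volume. So the total weight is $O(\int_Z\operatorname{dist}(x,Z^c)^{-1/2}dx)$. Now use the layer cake formula and $\int_0^\infty s^{-3/2}\min(\alpha s,\beta)\,ds=4\sqrt{\alpha\beta}$. ∎

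### Holes

A bounded open set $G$ is a *hole of cost at most $c$* if $\overline G$ lies in the interior of some tile $T^*$ and $T^*\setminus G$ has a tiling of weight at most $c$. Lemma 1 has the following consequence.

**(Cost bound.)** Suppose that $G$ lies in a fixed bounded region. Suppose also that $G^c$ is a union of full-dimensional convex polyhedra defined by a bounded total number of admissible hyperplanes. Then $G$ has cost $O(1)$, *whatever the denominators of these hyperplanes*.

For an open set $G$ in any Euclidean space, put
$$G^\varepsilon=\{x:\operatorname{dist}(x,G^c)>\varepsilon\},\qquad S_G(\varepsilon)=|G^\varepsilon|\qquad(\varepsilon\ge0).$$
The operation $G\mapsto G^\varepsilon$ commutes with finite intersections and products.

For bounded $S$ with $S(0)-S(\varepsilon)=O(\varepsilon)$, define
$$\mathcal PS(\varepsilon)=\sum_{n\in\mathbb Z}(4^n\varepsilon)^{-1/2}\big(S(0)-S(4^n\varepsilon)\big).$$
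Then
$$\mathcal P[S(4\,\cdot)]=2\,\mathcal PS,\qquad\mathcal PS_{G/4}=4^{-D}\mathcal PS_G\quad(G\subset\mathbb R^d).\tag{4}$$

A *family* is a finite formal sum $\mathcal G=\sum\mu_iG_i$ of holes with nonnegative rational multiplicities. Its cost and its function $S_{\mathcal G}$ are defined by linearity.

We will use the rhombus $\Diamond_t=\{0<\ell_1,\ell_2<2t\}$ and the prism $Q_t=(0,2t)^{d-2}\times\Diamond_t$. With $\rho=8/\sqrt3$,
$$S_{\Diamond_t}=\rho(t-\varepsilon)_+^2,\qquad S_{Q_t}=2^{d-2}\rho(t-\varepsilon)_+^d.$$

The renewal computation in the next proof is standard; compare [KPW, Theorem 3.1].

**Proposition 2.** *Suppose that $H$ is open, $\overline H\subset\operatorname{int}T$, the set $T\setminus H$ has a tiling of weight less than $1/4$, and $\mathcal PS_H$ is a positive constant. Then the conclusion of Theorem B holds in $\mathbb R^d$.*

*Proof.* We first refine the tiling to have weight exactly 1. Subdivide one tile, and then one of its children. Two consecutive levels now occur, each more than once, and the weight is still less than 1.

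Take a tile of maximal level, with weight $w$. The deficit $\Delta=1-(\text{total weight})$ is an integer multiple of $w$, because $4^D$ is an integer. Subdivide this tile completely $i$ times, where $i$ is maximal with $(2^i-1)w\le\Delta$. The remaining deficit is less than the total weight $2^iw$ of the resulting tiles, and it is an integer multiple of their common weight. Subdividing the right number of them once more gives total weight 1.

Write the tiles as $f_i(T)$, where $f_i$ is a similarity of ratio $r_i=4^{-k_i}$. Then $\sum r_i^D=1$ and $\gcd(k_i)=1$, and the OSC holds with $\operatorname{int}T$. Let $K$ be the attractor. It is Lebesgue null.

Since $\partial T\subset\bigcup f_i(\partial T)$, we have $\partial T\subset K$, and hence $\partial H\subset K$. So $T\setminus K$ is the disjoint union of the sets $f_w(H)$ over all finite words $w$, and their boundaries lie in $K$. With the renewal sequence $u_n=\sum_{r_w=4^{-n}}r_w^D$, we obtain
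$$\varepsilon^{-1/2}|K_\varepsilon\cap T|=\sum_{n\ge0}u_n(4^n\varepsilon)^{-1/2}\big(S_H(0)-S_H(4^n\varepsilon)\big).$$

The $n$th term is $O(\min\{(4^n\varepsilon)^{1/2},(4^n\varepsilon)^{-1/2}\})$. So the sum tends to $\mathcal M=u_\infty\mathcal PS_H>0$. Also $|K_\varepsilon\setminus T|=O(\varepsilon)$. Thus $K$ is Minkowski measurable, of dimension $D$.

Finally, $|K_\varepsilon\cap f_wT|=r_w^d|K_{\varepsilon/r_w}\cap T|$, so $\varepsilon^{-1/2}|K_\varepsilon\cap f_wT|\to r_w^D\mathcal M$. For each word length these limits sum to $\mathcal M$. Hence the local content exists and equals $\mathcal M$ times the natural self-similar measure. ∎

## 5. Polyhedra that produce $\sqrt\varepsilon$

Let $\mathcal S$ be the space of finite sums
$$R(\varepsilon)=\sum_t(t-\varepsilon)_+^2q_t(\varepsilon),$$
with *knots* $t\in\mathbb D\cap[\frac12,8]$ and real polynomials $q_t$ of degree at most $d-2$. This representation is unique. Let $\|R\|$ be the sum of the absolute values of all coefficients of the $q_t$.

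**Lemma 3.** *Let $A_1,\dots,A_m\subset\mathbb R^n$ be closed convex polyhedral cones with apex 0, and put $\Omega=(-L,L)^n\setminus\bigcup A_j$. If $L$ is large enough, then for every polynomial $P(x,\varepsilon)$ the function $\int_{\Omega^\varepsilon}P\,dx$ is a polynomial on $0\le\varepsilon\le5$, of degree at most $n+\deg P$.*

*Proof.* By scaling, it suffices to take $L=1$ and to find some interval $(0,\varepsilon_0)$ that works for all $P$. Let $B$ be the closed unit ball. By inclusion–exclusion, it suffices to integrate over the slices at height $\varepsilon$ of the sets
$$E=\{(x,\varepsilon):\varepsilon\ge0,\ |x_i|\le1-\varepsilon\text{ for all }i,\ x\in A_j+\varepsilon B\text{ for }j\in I\},$$
where $I\subset\{1,\dots,m\}$.

Each point $p$ is the centre of a ball in which every $A_j$, and every half-space $\{\pm x_i\le1\}$, is empty or agrees with a cone with apex $p$. Choose $\varepsilon_0$ so that every ball $B(x,2\varepsilon_0)$ with $x\in[-1,1]^n$ lies in one of these balls.

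Replace $B$ by a convex polytope $B'$ with $0\in B'\subset B$. Then $E$ becomes a polytope. If $(x,\varepsilon)\in E$ and $0<\varepsilon<\varepsilon_0$, then for a suitable $p$ the points $(p+\lambda(x-p),\lambda\varepsilon)$ lie in $E$ for all $\lambda$ near 1. So $E$ has no vertex with height in $(0,\varepsilon_0)$.

On this interval the slices therefore have a fixed combinatorial type, and their vertices move affinely. Triangulating them shows that the integral is a polynomial of degree at most $n+\deg P$. Now let $B'$ tend to $B$. A pointwise limit of polynomials of bounded degree is such a polynomial. ∎

Multiplicities must be nonnegative. The next lemma nevertheless allows coefficients of both signs, at the price of an error in $\mathcal S$.

**Lemma 4.** *Fix $\Omega$ as in Lemma 3, with $L$ an integer and with full-dimensional cones bounded by hyperplanes $x_i=0$ or $x_i=\pm x_j$. Let $W(x,\varepsilon)$ be a rational linear combination of products, each consisting of*

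- *at most $m_1$ factors $x_i$ or $\varepsilon$, and*
- *at most $m_2$ factors $(x_i-c)|x_i-c|$, with $c\in\mathbb D\cap[-L,L]$.*

*Let $\Lambda$ be the sum of the absolute values of the coefficients. Suppose that $n+m_1+2m_2<d-2$ and $t\in\mathbb D\cap[\frac12,5]$. Then there are a family $\mathcal G$ and $R\in\mathcal S$ with*
$$S_{\mathcal G}=\rho(t-\varepsilon)_+^2\int_{\Omega^\varepsilon}W\,dx+R,\qquad\operatorname{cost}(\mathcal G)+\|R\|=O_{d,\Omega}(\Lambda).$$

*Proof.* Fix a large integer $Y$. To each function $f$ in the table we attach two open convex polyhedra $P^\pm$, using one new coordinate $z$ or two new coordinates $z,z'$.

| $f$ | $P^\pm$ | $B$ |
|---|---|---|
| $1$ | $0<z<Y\pm1$ | $Y-2\varepsilon$ |
| $x_i$ | $0<z<Y\pm x_i$ | $Y-(1+\sqrt2)\varepsilon$ |
| $Y/2-\varepsilon$ | $P^+=\{0<z<Y\}$, $P^-=\emptyset$ | $Y/2-\varepsilon$ |
| $\frac12(x_i-c)\lvert x_i-c\rvert$ | $\max\{z',-z',\mp(x_i-c)\}<z<Y$ | $(Y-(1+\sqrt2)\varepsilon)^2-\frac12(x_i-c)^2$ |

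For $x\in[-L,L]^n$ and $\varepsilon\le5$, the fibre of $(P^\pm)^\varepsilon$ over $x$ has measure $B\pm f$. In the last row, this holds because all three lower bounds on $z$ rise by $\sqrt2\varepsilon$. The fibre is then a triangle of area $(Y-(1+\sqrt2)\varepsilon)^2$, with a tip of area $(\mp(x_i-c))_+^2$ removed. In every row, $B$ is a polynomial whose degree is at most the number of new coordinates.

By linearity it suffices to treat $W=\pm f_1\cdots f_m$, with each $f_j$ from the table. Add factors 1 until there are exactly $d-2-n$ new coordinates. For $\sigma\in\{\pm\}^m$ put
$$G_\sigma=\{(x,\mathbf z_1,\dots,\mathbf z_m):x\in\Omega,\ (x,\mathbf z_j)\in P_j^{\sigma_j}\text{ for all }j\}\times\Diamond_t.$$
Each $G_\sigma$ has cost $O(1)$ by the cost bound. Averaging over the $\sigma$ with a prescribed product of signs gives
$$2^{1-m}\sum_{\sigma_1\cdots\sigma_m=\pm}S_{G_\sigma}=\rho(t-\varepsilon)_+^2\int_{\Omega^\varepsilon}\Big(\prod B_j\pm\prod f_j\Big)dx.$$
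By Lemma 3, the contribution of $\prod B_j$ lies in $\mathcal S$ and has norm $O(1)$. ∎

From now on $\kappa$ is a small power of $\frac12$, and $\eta=\kappa^3$. Constants in $O(\cdot)$ may depend on $d$ and on the integer $M$ below, but not on $\kappa$ or $t$. **The constants $C$ and $C_0$ are absolute: they depend on neither $M$ nor $d$.** Put $c_*=\rho(\pi/4)^4$.

**Proposition 5.** *There is an integer $C_0\ge1$ such that the following holds whenever $M\ge1$, $d\ge2(M+C_0)$ and $\kappa$ is small. Let $t\in[1,4]$, and suppose that*

- *$\gamma\in\mathcal S$ vanishes outside $[t-\eta,t+\eta]$, the polynomials in its representation are rational of degree at most 3, and $\|\gamma\|=O(\eta^{-3})$;*
- *$g\in\mathbb Q[z]$ has degree at most $2d$ and coefficients $O(1)$, and $g(\sqrt\varepsilon)=O(\eta^M)$ on $[t,t+\eta/4]$.*

*Then there are a family $\mathcal G$ and $R\in\mathcal S$ with*
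$$S_{\mathcal G}=c_*\gamma(\varepsilon)g(\sqrt\varepsilon)+R,\qquad\operatorname{cost}(\mathcal G)+\|R\|=O(\kappa^{M-C_0}).$$

The proof encodes arithmetic in geometric constraints, in the spirit of Mnëv's universality theorem.

*Proof.* **Step 1: a system of equations.** Choose a positive $c_0\in\mathbb D$ with
$$\tau:=64c_0^2=\sqrt t-16\kappa+O(\kappa^2).$$
For $x=(e,a,b,k,c,v,w,h,y)\in(0,\infty)^9$ put
$$F_1=e-\varepsilon,\quad F_2=a-2^{-5},\quad F_3=b-2^{-19},\quad F_4=k-\kappa,\quad F_5=c-c_0,$$
$$F_6=v^2-2ea,\quad F_7=2ew-a^2,\quad F_8=2hw-2eb,\quad F_9=2yk-2va+c^2.$$

For fixed $\varepsilon$, the map $x\mapsto(F_1,\dots,F_9)$ is triangular. It is a diffeomorphism onto its image, with Jacobian $J=16vewk$. For $|\varepsilon-t|\le\eta$ it has a zero $x(\varepsilon)=x(t)+O(\kappa^2)$, at which
$$v=\frac{\sqrt\varepsilon}4,\quad w=\frac{2^{-11}}\varepsilon,\quad h=2^{-8}\varepsilon^2,\quad y=\frac{\sqrt\varepsilon-\tau}{128\kappa}=\frac18+O(\kappa),\quad\frac1J=\frac{2^{22}vw}\kappa.\tag{5}$$

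The variable $v$ supplies the square root, and $w$ allows division. The variable $h$ will lower degrees, and $y$ will supply the gain $\kappa^M$.

**Step 2: a polynomial with small coefficients.** The polynomial $g$ has bounded coefficients and is $O(\eta^M)$ on an interval of length $\asymp\eta$ starting at $\sqrt t$. By equivalence of norms on polynomials, its $i$th Taylor coefficient at $\sqrt t$ is $O(\eta^{M-i})$ for $i<M$. Re-expanding at the rational point $\tau$ gives
$$g(z)=\sum_{i<M}g_i(z-\tau)^i+(z-\tau)^Mg^\flat(z),\qquad g_i=O(\kappa^{M-i}).$$
Here $g^\flat$ has degree at most $2d$ and coefficients $O(1)$, and all coefficients are rational.

Replace the displayed factors $z-\tau$ by $128\kappa y$. In $g^\flat$, replace $z^{4i+j}$, $0\le j\le3$, by $(2^8h)^i(4v)^j$. Then multiply by $(2^{22}vw/\kappa)^{54}$. We obtain $\tilde g\in\mathbb Q[x]$, of degree at most $M+d/2+C$ and with coefficients $O(\kappa^{M-54})$. By (5),
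$$(J^{54}\tilde g)(x(\varepsilon))=g(\sqrt\varepsilon)\qquad(|\varepsilon-t|\le\eta).$$

**Step 3: evaluation as an integral.** Fix a $C^{28}$ piecewise polynomial $\chi_0$ with rational coefficients and dyadic knots, equal to 1 on $[-\frac14,\frac14]$ and to 0 outside $[-\frac12,\frac12]$. Choose $x^*\in\mathbb D^9$ within $\kappa/8$ of $x(t)$, and put
$$\chi(x)=\prod_i\chi_0\big((x_i-x_i^*)/\kappa\big).$$
Then $\chi$ is supported in $(0,\infty)^9$, and $\chi(x(\varepsilon))=1$ for $|\varepsilon-t|\le\eta$.

For compactly supported $u\in C^3(\mathbb R)$ we have $u(0)=-\frac12\int s_+^2u'''(s)\,ds$. Apply this in each coordinate $F_j$. With $\partial_j=\partial/\partial F_j$, we get
$$g(\sqrt\varepsilon)=\int U(x)\prod_{j=1}^9(F_j)_+^2\,dx,\qquad U=-2^{-9}J\,\partial_1^3\cdots\partial_9^3(\chi J^{54}\tilde g).\tag{6}$$

By Cramer's rule, $J\partial_j$ is a polynomial vector field with integer coefficients, independent of all parameters. Each of the 27 differentiations lowers the power of $J$ by at most 2. Therefore
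$$U=\sum_{|\alpha|\le27}P_\alpha\,\partial_x^\alpha\chi,$$
where $P_\alpha\in\mathbb Q[x]$ has degree at most $M+d/2+C$ and coefficients $O(\kappa^{M-54})$.

**Step 4: the factors $(F_j)_+$ as distance conditions.** For $6\le j\le9$ we have $F_j=N_j^+-N_j^-$, where $N_j^\pm$ is the sum of the squares of the following orthonormal linear forms.

| $j$ | forms in $N_j^+$ | forms in $N_j^-$ |
|---|---|---|
| 6 | $v,\ (e-a)/\sqrt2$ | $(e+a)/\sqrt2$ |
| 7 | $(e+w)/\sqrt2$ | $a,\ (e-w)/\sqrt2$ |
| 8 | $(h+w)/\sqrt2,\ (e-b)/\sqrt2$ | $(h-w)/\sqrt2,\ (e+b)/\sqrt2$ |
| 9 | $c,\ (y+k)/\sqrt2,\ (v-a)/\sqrt2$ | $(y-k)/\sqrt2,\ (v+a)/\sqrt2$ |

By (5), at $x(t)$ all these forms exceed a positive absolute constant, and $N_j^\pm\le0.6\,t^2$. So for small $\kappa$ and $|\varepsilon-t|\le\eta$, the forms are positive and $N_j^\pm<\varepsilon^2$ throughout $\operatorname{supp}\chi$.

Add eight coordinates $s_j,s_j'$, $6\le j\le9$. Let $A_j^\pm\subset\mathbb R^{17}$ be the cone on which $s_j$, $s_j'$ and all forms in $N_j^\pm$ are nonpositive. Let $d_j^\pm$ be the distance to this cone. Over $\operatorname{supp}\chi$,
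$$(d_j^\pm)^2=N_j^\pm(x)+(s_j)_+^2+(s_j')_+^2.$$

Fix a compactly supported $C^1$ piecewise polynomial $\varphi$, with rational coefficients and dyadic knots, such that $\varphi=1$ on $[0,5]$ and $\int_{-\infty}^0\varphi=0$. Then
$$\iint\varphi(s_j)\varphi(s_j')\,\mathbf 1[d_j^-\le\varepsilon<d_j^+]\,ds_j\,ds_j'=\frac\pi4(F_j)_+.\tag{7}$$
Indeed, where one of $s_j,s_j'$ is negative, the indicator does not depend on that variable, so this region contributes zero. What remains is the area of the quarter annulus $\varepsilon^2-N_j^+<s_j^2+s_j'^2\le\varepsilon^2-N_j^-$.

Let $d_0$ be the distance to the half-space $\{e\le0\}$. Then $(F_1)_+^2=(e-\varepsilon)^2\mathbf 1[d_0>\varepsilon]$. Put
$$W=U\,(e-\varepsilon)^2\prod_{j=2}^5(F_j)_+^2\prod_{j=6}^9F_j\,\varphi(s_j)\varphi(s_j').$$
By (6) and (7), for $|\varepsilon-t|\le\eta$,
$$\Big(\frac\pi4\Big)^4g(\sqrt\varepsilon)=\int_{\mathbb R^{17}}W\,\mathbf 1[d_0>\varepsilon]\prod_{j=6}^9\mathbf 1[d_j^+>\varepsilon]\big(1-\mathbf 1[d_j^->\varepsilon]\big)=\sum_{i=1}^{16}\pm\int_{\Omega_i^\varepsilon}W.\tag{8}$$
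Each $\Omega_i$ is $(-L,L)^{17}$ with some of these nine cones removed. We take $L$ to be an absolute integer, so large that Lemma 3 applies and $W$ is supported in $(-L+5,L-5)^{17}$.

**Step 5: conclusion.** A $C^1$ piecewise polynomial in one variable $z$ is a polynomial plus polynomial multiples of the functions $(z-z_0)|z-z_0|$, where $z_0$ runs through its knots. So $W$ has the form required in Lemma 4, with
$$m_1\le M+d/2+C,\qquad m_2\le21,\qquad\Lambda=O(\kappa^{M-C}).$$

Multiply (8) by $\rho\gamma(\varepsilon)=\rho\sum_{t'}(t'-\varepsilon)_+^2q_{t'}(\varepsilon)$. The resulting identity holds for all $\varepsilon\ge0$, since $\gamma$ vanishes when $|\varepsilon-t|>\eta$. Apply Lemma 4 to each $\Omega_i$, each knot $t'$ and the function $\pm q_{t'}W$.

For a large enough absolute $C_0$, the dimension condition of Lemma 4 follows from $d\ge2(M+C_0)$. The total cost and error are $O(\|\gamma\|\kappa^{M-C})=O(\kappa^{M-C_0})$. ∎

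## 6. A family with constant periodisation

Fix $M=C_0+8$ and any $d\ge d_0:=2(M+C_0)$. Fix also distinct numbers $b_0,\dots,b_{d-2}\in\mathbb D\cap[16,24]$.

**Lemma 6.** *For every $R\in\mathcal S$ and $\zeta>0$ there are a family $\mathcal G$ and rational numbers $\nu_i\ge0$ with*
$$\mathcal PS_{\mathcal G}=\mathcal P\Big(R+\sum_i\nu_iS_{Q_{b_i}}\Big),\qquad\operatorname{cost}(\mathcal G)+\sum_i\nu_i\le O(\|R\|)+\zeta.$$

*Proof.* Let $\mathcal S'\subset\mathcal S$ be the finite-dimensional subspace that uses only the knots of $R$. It has the basis
$$e_{t,i}=(t-\varepsilon)_+^2(b_i-\varepsilon)^{d-2}.$$
The $\ell^1$ norm in this basis is equivalent to $\|\cdot\|$, with constants independent of the knots.

The holes
$$(0,2b_i)^{d-2}\times\Diamond_t\qquad\text{and}\qquad(0,2b_i)^{d-2}\times\big(\Diamond_{b_i}\cap\{\ell_1+\ell_2>t\}\big)$$
have cost $O(1)$. Their functions $S_G$ are $2^{d-2}\rho\,e_{t,i}$ and $S_{Q_{b_i}}-2^{d-5}\rho\,e_{t,i}$, respectively. This proves the lemma, with $\zeta=0$, for the dense set of elements of $\mathcal S'$ with coordinates in $\rho\mathbb Q$.

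To reach $R$ exactly, we use holes that depend on a real parameter.

*Sliding holes.* Let $U=(0,2b_i)^{d-3}\times\Diamond_t\subset\mathbb R^{d-1}$. Cut it into $4^{d-1}$ translates $U_j$ of $U/4$. For $|\theta|<1$ put
$$G_\theta=\big((0,20+\theta)\times U\big)\cup\bigcup_{j=1}^{4^{d-1}}\big((40j+\theta,40j+20)\times U_j\big).$$
Its complement in a large tile consists of a fixed union of grid tiles and the prisms $[20+\theta,40j+\theta]\times\overline{U_j}$. These prisms are translates of fixed unions of grid tiles. So the cost is bounded independently of $\theta$. We have
$$S_{G_\theta}(\varepsilon)=(20+\theta-2\varepsilon)S_U(\varepsilon)+(20-\theta-2\varepsilon)S_U(4\varepsilon).$$
By (4), $\mathcal PS_{G_\theta}=\mathcal P[(60-3\varepsilon-\theta)S_U]$. The function in brackets lies in $\mathcal S'$. Varying $\theta$ moves it in the direction $(t-\varepsilon)_+^2(b_i-\varepsilon)^{d-3}$.

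*Hinged holes.* Let $0<\theta<\pi/6$. Remove from $(-200,200)^2$ two closed squares of side 100 that share a vertex at the origin and leave angles $\frac\pi2\pm\theta$ between them. Call the result $Y_\theta$. For $\varepsilon\le8$,
$$S_{Y_\theta}(\varepsilon)=(400-2\varepsilon)^2-2\cdot100^2-800\varepsilon-\frac{3\pi}2\varepsilon^2+\frac2{\cos\theta}\varepsilon^2.$$
The last two terms come from the six free vertices and the two wedges. A wedge of angle $\alpha$ contributes $\varepsilon^2\cot(\alpha/2)$.

The hole $Y_\theta\times(0,2b_0)^{d-4}\times\Diamond_t$ has cost bounded independently of $\theta$, because the tilings of the two removed prisms can be rotated with them. Its function $S_G$ lies in $\mathcal S'$. Varying $\theta$ moves it in the direction $(t-\varepsilon)_+^2\varepsilon^2(b_0-\varepsilon)^{d-4}$.

For each knot $t$, take the sliding holes with $0\le i\le d-3$ and one hinged hole, with independent parameters. The directions just found form a basis of $\mathcal S'$. So there is a nonempty bounded open set $\mathcal U\subset\mathcal S'$ such that, for every $R''\in\mathcal U$, some family $\mathcal F$ of uniformly bounded cost satisfies $\mathcal PS_{\mathcal F}=\mathcal PR''$.

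For any rational $\mu>0$ we can write $R=R'+\mu R''$, with $R'$ in the dense set above and $R''\in\mathcal U$. Taking $\mu$ small proves the lemma. ∎

**Proposition 7.** *Let $\mathcal T=\eta\mathbb Z\cap[1,8]$. For small $\kappa$ there are rational numbers $n_t\ge0$, $t\in\mathcal T$, and a family $\mathcal G$ such that*
$$\mathcal P\Big(\sum_tn_tS_{Q_t}+S_{\mathcal G}\Big)=c_*,\qquad\sum_tn_t\asymp1,\qquad\operatorname{cost}(\mathcal G)=O(\kappa^5).$$

*Proof.* **An approximate solution.** The function $\Xi=\mathcal P[(1-\cdot)_+^d]$ is positive, of class $C^{d-1}$, and invariant under $z\mapsto4z$. Choose a smooth $\psi\ge0$, positive exactly on $(1,8)$, with $\sum_n\psi(4^nt)=1$ for $t>0$. Then
$$\int\psi(t)\,\Xi(\varepsilon/t)\,\frac{dt}t=I:=\int_1^4\Xi(z)\,\frac{dz}z\qquad\text{for all }\varepsilon>0.$$

For $t\in\mathcal T$ choose a rational $m_t\ge0$ within $\eta^d$ of $\eta\psi(t)t^{-d-1/2}/I$. Put $\Psi=\sum_tm_t(t-\varepsilon)_+^d$. By Poisson summation, a Riemann sum of mesh $\eta$ for a compactly supported $C^{d-1}$ function has error $O(\eta^{d-1})$. Hence, uniformly in $\varepsilon$,
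$$\mathcal P\Psi(\varepsilon)=\sum_tm_tt^D\,\Xi(\varepsilon/t)=1+O(\eta^{d-1}).$$

Put
$$p(\varepsilon)=\sqrt\varepsilon\,\mathcal P\Psi(\varepsilon)=\sum_{n\in\mathbb Z}2^{-n}\big(\Psi(0)-\Psi(4^n\varepsilon)\big),\qquad\Gamma(\varepsilon)=\sqrt\varepsilon-p(\varepsilon).$$
Then $\Gamma(4\varepsilon)=2\Gamma(\varepsilon)$, and $\Gamma=O(\eta^M)$ on $[\frac12,5]$.

**Cancelling the error.** Enumerate $\bigcup_n4^n(\frac\eta4\mathbb Z\cap[1,4])$ increasingly as $(t_j)_{j\in\mathbb Z}$, with $t_0=1$ and $t_N=4$. For $0\le j<N$, on $[t_{j-1},t_{j+1}]$ we have
$$p=p_j+a_j(t_j-\varepsilon)_+^d,$$
where $p_j$ is a polynomial of degree at most $d$. Both $a_j$ and the coefficients of $p_j$ are rational and $O(1)$. This is because $\sum m_t=O(1)$ and, coefficient by coefficient, both tails of the series for $p$ are rational geometric series.

Let $\beta_j$ be the $C^1$ function supported on $[t_{j-1},t_{j+1}]$ that is cubic on each side of $t_j$ and has $\beta_j(t_j)=1$, $\beta_j'(t_j)=0$. Then $\sum_{j\in\mathbb Z}\beta_j=1$ and $\beta_{j+N}(4\varepsilon)=\beta_j(\varepsilon)$. So the function $E=-\Gamma\sum_{j=0}^{N-1}\beta_j$ satisfies
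$$\mathcal PE=\Gamma/\sqrt\varepsilon=1-\mathcal P\Psi.\tag{9}$$

Each summand of $E$ can be written as
$$-\beta_j\Gamma=\beta_j\cdot\big(p_j(\varepsilon)-\sqrt\varepsilon\big)+\beta_j\,(t_j-\varepsilon)_+^2\cdot a_j(t_j-\varepsilon)^{d-2}.$$
Both terms have the form $\gamma(\varepsilon)g(\sqrt\varepsilon)$ of Proposition 5, with $t=t_j$. There are $O(\kappa^{-3})$ terms, and $M-C_0=8$. We therefore obtain a family $\mathcal G_1$ and $R_1\in\mathcal S$ with
$$S_{\mathcal G_1}=c_*E+R_1,\qquad\operatorname{cost}(\mathcal G_1)+\|R_1\|=O(\kappa^5).$$

**Removing the remainder.** Choose rational $n_t'\ge0$ such that $R_2=c_*\Psi-\sum n_t'S_{Q_t}$ has norm at most $\kappa^5$. Apply Lemma 6 to $R_2-R_1$, with $\zeta=\kappa^5$. This gives a family $\mathcal G_2$ of cost $O(\kappa^5)$ and numbers $\nu_i=O(\kappa^5)$. By (9) and (4),
$$\mathcal P\Big(\sum_tn_t'S_{Q_t}-\sum_i4^D\nu_iS_{Q_{b_i/4}}+S_{\mathcal G_1}+S_{\mathcal G_2}\Big)=c_*\mathcal P(\Psi+E)=c_*.$$

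For small $\kappa$, the points $b_i/4\in[4,6]$ belong to $\mathcal T$, and $n'_{b_i/4}\asymp\eta=\kappa^3$. So the coefficients remain nonnegative when the first two sums are combined. Take these coefficients as the $n_t$, and put $\mathcal G=\mathcal G_1+\mathcal G_2$. ∎

## 7. Packing the holes

We now construct the set $H$ required by Proposition 2. Put $r=\kappa^8$, which is a power of $1/4$.

The numbers $\lambda>0$ for which $\lambda$ times every multiplicity in Proposition 7 is dyadic form a dense set. Choose one such that the numbers $V_t=\lambda\sqrt r\,n_t|Q_t|$ satisfy
$$|T|<\sum_tV_t<|T|+r.$$
Then $\lambda\asymp\kappa^{-4}$.

**The prisms.** Cut $T$ by admissible hyperplanes $x_1=\text{const}$ into convex slabs $P_t$, one for each $t$ with $n_t>0$, such that $V_t-2r\le|P_t|\le V_t$.

For each $t$, consider the lattice subdivision of $\mathbb R^d$ into translates of the parallelepiped $r\overline{Q_{t+r^2}}$. In every cell contained in $P_t$, place a concentric translate of $rQ_t$. Let $N_t$ be the number of these prisms, and let $Z_t$ be $P_t$ with them removed. The set $Z_t$ is a finite union of grid tiles, and it has two parts.

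- The part outside the complete cells lies within $O(r)$ of $\partial P_t$. It has volume $O(r)$, and only $O(r^{1-d})$ prisms are within distance $r$ of it.
- The part inside the complete cells has volume $O(r^2)$. There are $O(r^{-d})$ prisms in all.

For $s\le r$, the $s$-neighbourhood of the boundary of one prism has volume $O(sr^{d-1})$, and that of $\partial P_t$ has volume $O(s)$. Hence, for all $s>0$,
$$|\{x\in Z_t:\operatorname{dist}(x,Z_t^c)\le s\}|=O\big(\min(s,r)+\min(s/r,r^2)\big).$$
By Lemma 1, $Z_t$ has a tiling of weight $O(\sqrt r)$. So $Z=\bigcup_tZ_t$ has a tiling of weight $O(\sqrt r/\eta)=O(\kappa)$.

By (4), the prisms placed in $P_t$ contribute the same periodisation as $Q_t$ with multiplicity $N_tr^D$. The missing multiplicity is
$$\lambda n_t-N_tr^D=\frac{V_t-N_tr^d|Q_t|}{\sqrt r\,|Q_t|}.$$
It is dyadic, nonnegative and $O(\sqrt r)$. It remains to insert the family
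$$\mathcal G'=\lambda\mathcal G+\sum_t(\lambda n_t-N_tr^D)\,Q_t.$$
This family has dyadic multiplicities and cost $O(\kappa^{-4}\kappa^5+\sqrt r/\eta)=O(\kappa)$.

**The remaining holes.** Replacing a term $\mu G$ by $4^D\mu\,(G/4)$ changes neither the cost nor the periodisation. Do this repeatedly. For any large $n$ we can arrange that all multiplicities are integers and that all surrounding tiles $T^*$ have level $n$. With $\kappa$ fixed, the total number $N'$ of holes is a constant times $4^{nD}$, which is $o(4^{nd})$ as $n\to\infty$.

Take one tile in the tiling of $Z$, of level $j$ and weight $w$. For large $n$ we have $N'<4^{(n-j)d}$. Using the expansion of $N'$ in base $4^d$, cut this tile into $N'$ tiles of level $n$ and at most $4^d$ further tiles of each level $j+1,\dots,n$. The further tiles have total weight at most
$$4^dw\sum_{l\ge1}4^{-lD}\le3w.$$
In each of the $N'$ tiles place one hole of $\mathcal G'$, together with the tiling of its complement.

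Let $H$ be the union of all the prisms and holes placed. Their closures are pairwise disjoint and lie in $\operatorname{int}T$. By Proposition 7,
$$\mathcal PS_H=\lambda c_*.$$
The set $T\setminus H$ has a tiling of weight $O(\kappa)$, which is less than $1/4$ for small $\kappa$. Proposition 2 now gives Theorem B. ∎
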